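\documentclass[11pt]{amsart}

\usepackage{amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\dfn}[1]{\textbf{#1}}
\DeclareMathOperator{\lk}{lk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Null-Homologous Tori in Milnor Fibers]{Null-Homologous Lagrangian Tori of Maslov Class Zero in Milnor Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Milnor fiber of every isolated hypersurface singularity in $\cc^3$ of large multiplicity contains an exact Lagrangian torus of Maslov class zero that is null-homologous, as well as such tori of every divisibility in homology. As a corollary, the link of the singularity has infinitely many Liouville fillings with vanishing first Chern class that are not homeomorphic to Stein domains.
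\end{abstract}


\maketitle

\section{Introduction}
\label{sec:intro}

Much of what is known about closed exact Lagrangian submanifolds suggests that they should be visible in homology. In the cotangent bundle of a closed simply connected spin manifold, for example, those that are spin and have Maslov class zero project to the base with degree $\pm 1$ \cite{fss}. In the Milnor fiber of a simple surface singularity they are all spheres \cite{ritter}, so their classes have square $-2$ and are primitive. Primitivity also holds, for Maslov class zero, in the higher-dimensional $A_2$ Milnor fibers \cite{as:plumbings}. Eliashberg, Ganatra, and Lazarev \cite{egl} asked whether every exact Lagrangian in a Weinstein domain is regular, a property that forces a closed, connected, oriented Lagrangian to represent a primitive class.

For a torus in a $4$-manifold, the intersection form imposes no such constraint, but the Maslov class can. A Lagrangian torus of Maslov class zero in a K\"ahler $4$-torus or K3 surface always represents a non-zero primitive class. This was proven for particular forms by Abouzaid and Smith \cite{as:torus} and by Sheridan and Smith \cite{ss}, and in general by Entov and Verbitsky \cite{ev}; see also \cite{smirnov}. Milnor fibers of surface singularities are open counterparts of K3 surfaces, being simply connected with trivial canonical bundle, and Keating \cite{keating:tori} raised the problem of determining their exact Lagrangians. We take up the homological part of that problem:

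\begin{quote}
Must an exact Lagrangian torus of Maslov class zero in a $4$-dimensional Milnor fiber be non-zero in homology? Must its class be primitive?
\end{quote}

Keating proved that the Milnor fiber of every non-simple surface singularity contains such a torus in a primitive class \cite{keating:tori}, and Capovilla-Searle found infinite families of exact tori in Milnor fibers \cite{cs}. The closest earlier work is \cite{keating:families}, in which Keating builds exact and monotone tori in Brieskorn--Pham hypersurfaces with considerable control over their classical invariants. We know of no null-homologous example in the literature. Our main result answers both questions in the negative.

\begin{thm} \label{thm:main}
There is an integer $m$ with the following property. Let $f: (\cc^3,0) \to (\cc,0)$ be an isolated singularity of multiplicity at least $m$, and let $M_f$ be its Milnor fiber. Then there is a primitive class $v \in H_2(M_f;\zz)$ such that, for every integer $k \geq 0$, the class $kv$ is represented by an embedded exact Lagrangian torus $T_k \subset M_f$ of Maslov class zero. In particular, $T_0$ is null-homologous.
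\end{thm}

The theorem applies to the Fermat singularities $x^d+y^d+z^d$ for all large $d$; we do not compute a value of $m$. It shows that the results on K3 surfaces and $4$-tori do not extend to Stein surfaces with trivial canonical bundle, and the tori $T_k$ with $k \neq 1$ are not regular.

A null-homologous Lagrangian torus has both a Lagrangian framing and a homological one, and their difference is an invariant studied by Fintushel and Stern \cite{fs}. The two framings of $T_0$ disagree, which has a consequence for fillings:

\begin{cor} \label{cor:fillings}
For $f$ as in Theorem~\ref{thm:main}, the contact manifold $\partial M_f$ has Liouville fillings $M_0, M_2, M_3, \ldots$ with $c_1(M_j)=0$ and $H_1(M_j;\zz) \cong \zz/j\zz$. None of them is homeomorphic to a Stein domain.
\end{cor}

Liouville domains that are not Stein go back to McDuff \cite{mcduff}. The point of the corollary is that the boundary is the link of a hypersurface singularity with its canonical contact structure.

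The idea of the construction is as follows. A one-holed torus $F$ contains simple closed curves $a$, $b$, and $e$ whose classes sum to zero. Their products with the zero section of $T^*S^1$ are Lagrangian tori, and these become disjoint when two of them are pushed off the zero section in opposite directions. After attaching two round handles to $F \times T^*S^1$, we join the three tori into one by two circle's worths of band sums. The bands are placed on opposite sides of $e$, so their contributions to the Maslov class cancel. Building Lagrangian tori as circle bundles over curves is a familiar device \cite{ep, keating:families}; what is new here is the configuration.

The paper is organized as follows. Section~\ref{sec:liouville} sets notation and reduces questions about tori to questions about curves on a surface. Section~\ref{sec:milnor} assembles known results on Lefschetz fibrations into a means of moving Lagrangians into Milnor fibers. We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof} and Corollary~\ref{cor:fillings} in Section~\ref{sec:cor}.

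\section{Liouville Domains and their Lagrangians}
\label{sec:liouville}

In this section, we fix conventions and prove three elementary lemmas about curves on surfaces and the tori that lie over them. We take for granted the basic theory of Liouville and Weinstein domains as presented in \cite{ce}. Homology has integer coefficients, and $S^1 = \rr/\zz$.

\subsection{Liouville Embeddings}

We write $Z$ for the Liouville vector field of a Liouville domain $(W,\lambda)$ and $\widehat{W}$ for its completion. We call $W$ \dfn{Weinstein} if it is deformation equivalent to a domain built from Weinstein handles. A Lagrangian $L$ is \dfn{exact} if $\lambda|_L$ is exact.

\begin{defn}
A \dfn{Liouville embedding} $j: (W,\lambda) \to (W',\lambda')$ is a codimension zero embedding such that $j^*\lambda' - c\lambda$ is exact for some constant $c>0$.
\end{defn}

Liouville embeddings take exact Lagrangians to exact Lagrangians. So does the flow of $-Z$, which carries any compact subset of $\widehat{W}$ into the interior of $W$. Deformation equivalent domains have exact symplectomorphic completions \cite[Proposition 11.8]{ce}, so there is a Liouville embedding from either one into the other that is a homotopy equivalence.

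\subsection{Maslov Classes and Winding Numbers}

A \dfn{volume form} on a symplectic $4$-manifold will mean a nowhere zero $(2,0)$-form $\Omega$ for a compatible almost complex structure. Only its homotopy class matters. The \dfn{phase} of an oriented Lagrangian surface $L$ is the circle-valued function $\arg \Omega(v_1,v_2)$, where $(v_1,v_2)$ is a positive basis of $TL$. Twice the class of the phase in $H^1(L)$ is the \dfn{Maslov class} of $L$. Any two volume forms on $W$ differ by an element of $H^1(W)$, so the Maslov class does not depend on $\Omega$ when $W$ is simply connected.

The analogous structure on an oriented surface is a \dfn{framing}, i.e.\ a nowhere zero vector field. A framing assigns a winding number $w(c) \in \zz$ to each oriented simple closed curve $c$, and $w(c)$ is invariant under isotopy. If the boundary components of a compact subsurface $P$ are oriented so that $P$ lies to their left, then the Poincar\'e--Hopf theorem gives
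\begin{equation} \label{eq:ph}
\sum_{c \subset \partial P} w(c) = \chi(P).
\end{equation}

\begin{lem} \label{lem:band}
Let $e$, $c_+$, and $c_-$ be disjoint oriented simple closed curves on a framed surface. Let $\eta_+$ be an arc from the left side of $e$ to the left side of $c_+$, and let $\eta_-$ be an arc from the right side of $e$ to the right side of $c_-$. Suppose that the arcs are embedded and disjoint, and that they meet the curves only at their endpoints. Then the band sum $\gamma$ of the three curves along $\eta_\pm$ satisfies
\[ [\gamma] = [e]+[c_+]+[c_-] \quad \text{and} \quad w(\gamma) = w(e)+w(c_+)+w(c_-). \]
\end{lem}

\begin{proof}
Let $\gamma_1$ be the band sum of $e$ and $c_+$. A neighborhood of $\eta_+$, together with collars on the left of $e$ and $c_+$, forms a pair of pants whose oriented boundary is isotopic to $e \cup c_+ \cup -\gamma_1$. By Equation~\eqref{eq:ph},
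\[ w(\gamma_1) = w(e)+w(c_+)+1. \]
The arc $\eta_-$ joins the right sides of $\gamma_1$ and $c_-$, so the corresponding pair of pants has oriented boundary isotopic to $-\gamma_1 \cup -c_- \cup \gamma$. Hence
\[ w(\gamma) = w(\gamma_1)+w(c_-)-1. \]
The same two pairs of pants give the relation in homology.
\end{proof}

\subsection{Fibered Hypersurfaces}

All of our tori will lie in a single hypersurface of the following kind.

\begin{defn}
A \dfn{fibered hypersurface} in an exact symplectic $4$-manifold $(X,\lambda)$ is the image $N$ of an injective immersion $\iota: \Sigma \times S^1 \to X$ such that:
\begin{enumerate}
\item the \dfn{base} $\Sigma$ is a connected surface, and
\item $\iota^*\lambda$ is the pullback of a $1$-form $\beta$ on $\Sigma$ for which $d\beta$ is an area form.
\end{enumerate}
\end{defn}

We orient $\Sigma$ by $d\beta$. The \dfn{fibers} $\iota(\{x\} \times S^1)$ are the integral curves of the kernel of $d\lambda|_N$, so they are determined by $N$. For an oriented simple closed curve $\gamma \subset \Sigma$, we set
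\[ T(\gamma) = \iota(\gamma \times S^1), \]
with the product orientation. This is an embedded Lagrangian torus, and it is exact if and only if $\int_\gamma \beta = 0$. The assignment $[\gamma] \mapsto [T(\gamma)]$ is the restriction of a homomorphism $H_1(\Sigma) \to H_2(X)$.

\begin{lem} \label{lem:maslov}
A volume form on $X$ determines an integer $d$ and a framing of $\Sigma$ such that $T(\gamma)$ has Maslov class zero if and only if $d=0$ and $w(\gamma)=0$.
\end{lem}

\begin{proof}
For $(x,\theta) \in \Sigma \times S^1$, define a real-linear map
\[ \Phi_{x,\theta}: T_x\Sigma \to \cc, \qquad \Phi_{x,\theta}(\xi) = \Omega(\iota_*\xi, \iota_*\partial_\theta). \]
If $\xi \neq 0$, then the two vectors span a Lagrangian plane, on which $\Omega$ does not vanish. Thus $\Phi_{x,\theta}$ is an isomorphism. The degree $d$ of $\theta \mapsto \arg \Phi_{x,\theta}(\xi)$ is independent of $x$ and of $\xi \neq 0$ by continuity, and it is the degree of the phase of $T(\gamma)$ along a fiber. Frame $\Sigma$ by the vector field $\Phi_{x,0}^{-1}(1)$. The degree of the phase along $\gamma \times \{0\}$ is then $\pm w(\gamma)$. These two loops generate $H_1(T(\gamma))$.
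\end{proof}

\begin{lem} \label{lem:exact}
Suppose that $\Sigma$ has a cylindrical end of infinite area. Then every non-separating simple closed curve $\gamma \subset \Sigma$ is isotopic to one over which $\beta$ integrates to zero.
\end{lem}

\begin{proof}
Either side of $\gamma$ may be joined to the end by an arc in $\Sigma \setminus \gamma$. Push a segment of $\gamma$ along such an arc and then across a large disk in the end. By Stokes' theorem, $\int_\gamma \beta$ changes by the area swept out, with a sign that depends on the chosen side. This area may be any positive number.
\end{proof}

\subsection{Round Handles}
\label{ssec:round}

We will connect fibered hypersurfaces using symplectic round handles \cite{adachi, avdek}. The model is the product of $T^*S^1$ with a $2$-dimensional Weinstein $1$-handle. On $S^1 \times \rr^3$, with coordinates $(\theta,y,u,s)$, set
\[ \lambda = y\,d\theta + 2s\,du + u\,ds, \qquad Z = y\partial_y + 2s\partial_s - u\partial_u. \]
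The field $Z$ points into $\{|u| \leq 1\}$ along $\{u = \pm 1\}$, where $\lambda$ restricts to $y\,d\theta \pm ds$. The handle $H$ is a thin $\theta$-invariant neighborhood of the Lagrangian annulus $\{y=s=0\}$ in $\{|u| \leq 1\}$.

Suppose that two disjoint Legendrian circles in $\partial W$ have neighborhoods with coordinates $(\theta,y,z)$ in which the contact form is $dz + y\,d\theta$ and the circle is $\{y=0,\ z=z_0\}$. We attach $H$ by identifying $(\theta,y,\pm 1,s)$ with $(\theta,y,z_0 \pm s)$, matching the Liouville flows, and smoothing the corners $\theta$-invariantly. The field $Z$ is gradient-like for $y^2+s^2-u^2$, and a small exact perturbation of $\lambda$ splits the critical circle into points of index $1$ and $2$. Up to deformation, we have therefore attached a Weinstein $1$-handle and a Weinstein $2$-handle.

Notice that $H \cap \{y=0\}$ is a fibered hypersurface tangent to $Z$. Its base is a band in the $(u,s)$ plane.

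\section{Lefschetz Fibrations and Milnor Fibers}
\label{sec:milnor}

We will first construct our tori in a small Weinstein domain. The purpose of this section is to embed such a domain into Milnor fibers without changing Maslov classes or divisibilities. The argument is a combination of known results, which we state first.

\subsection{Abstract Lefschetz Fibrations}

Let $S$ be a compact connected oriented surface with boundary, and let $C_1, \ldots, C_n \subset S$ be homologically non-trivial simple closed curves. Choose a Weinstein structure on $S$ and exact representatives of the curves. The \dfn{total space} $|S; C_1, \ldots, C_n|$ is obtained from $S \times D^2$ by attaching Weinstein $2$-handles along Legendrian lifts of the $C_i$, placed in cyclic order in $S \times \partial D^2$. Its deformation class does not depend on the choices: Liouville forms on $S$ form a convex set, and isotopic exact curves are exact isotopic in $\widehat{S}$. It is also unchanged by \dfn{Hurwitz moves}, which replace a consecutive pair $(C,C')$ by $(C', \tau_{C'}C)$ or by $(\tau_C^{-1}C', C)$, where $\tau$ denotes a Dehn twist. See \cite{gp} and \cite[\S 16]{seidel}.

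\begin{thm}[\cite{gp}] \label{thm:gp}
Every connected $4$-dimensional Weinstein domain is deformation equivalent to a total space $|S; C_1, \ldots, C_n|$.
\end{thm}

Homotopy classes of volume forms on $S \times D^2$ correspond to homotopy classes of framings of $S$. The obstruction to extending a volume form over the $i^{th}$ handle is the rotation number of the attaching circle, which is $w(C_i)$. An extension is unique up to homotopy, since attaching $2$-handles is injective on $H^1$. Thus, volume forms on the total space correspond to framings of $S$ with $w(C_i)=0$ for all $i$.

We will need the following observation of Auroux.

\begin{lem}[\cite{auroux}] \label{lem:auroux}
Let $B = (B_1, \ldots, B_N)$ be a sequence of curves such that $\tau_{B_N} \cdots \tau_{B_1}$ fixes every simple closed curve up to isotopy. If $\psi$ lies in the group generated by the twists $\tau_{B_i}$, then $\psi(B)$ is Hurwitz equivalent to $B$.
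\end{lem}

\begin{proof}
Moving $B_1$ to the end of the sequence by moves of the first type yields $B' = (B_2, \ldots, B_N, B_1)$. Using moves of the second type instead yields $\tau_{B_1}^{-1}(B')$. Hence $B$ is equivalent to each of its cyclic shifts and to $\tau_{B_1}^{-1}(B)$, and therefore to $\tau_{B_i}^{-1}(B)$ for every $i$. The classes $\psi$ for which $\psi(B)$ is equivalent to $B$ form a group.
\end{proof}

\subsection{Milnor Fibers}

The Milnor fiber of an isolated singularity $f: (\cc^3,0) \to (\cc,0)$ is the intersection $M_f$ of a nearby smooth level set with a small ball. It is a Liouville domain, well defined up to deformation, and it is homotopy equivalent to a wedge of $2$-spheres \cite{milnor}. As a smooth hypersurface in $\cc^3$, it carries a volume form $\Omega_f$, which is unique up to homotopy.

A singularity $f$ is \dfn{adjacent} to $g$ if arbitrarily small perturbations of $f$ have a singularity equivalent to $g$.

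\begin{thm}[{\cite[Lemma 9.9]{keating:twists}, \cite[\S 2]{keating:tori}}] \label{thm:adjacent}
If $f$ is adjacent to $g$, then there is a Liouville embedding $M_g \to M_f$.
\end{thm}

A Morsification of $g$ extends to one of $f$, and the embedding takes a distinguished basis of vanishing cycles for $g$ to part of such a basis for $f$. In particular, it identifies $H_2(M_g)$ with a direct summand of $H_2(M_f)$.

Next, let $h(x,y) = x^\nu + y^{\nu+1}$ with $\nu \geq 5$. Its Milnor fiber $S_h$ is a surface of genus $\nu(\nu-1)/2$ with connected boundary. Let $V = (V_1, \ldots, V_\mu)$ be a distinguished basis of vanishing cycles for $h$. We use three classical facts; see \cite{agv, milnor}, and see \cite[\S 2]{keating:tori} for the symplectic form of the last.
\begin{enumerate}
\item The vanishing cycles of $h$ form a single orbit of the group $\Gamma_h$ generated by the twists $\tau_{V_i}$.
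\item Since $h$ is weighted homogeneous, the $\nu(\nu+1)^{th}$ power of its monodromy $\tau_{V_\mu} \cdots \tau_{V_1}$ is the Dehn twist about $\partial S_h$.
\item For $r \geq 2$, projection to $z$ presents the Milnor fiber of $h(x,y)+z^r$ as the total space $|S_h; V^r|$, where $V^r$ is the sequence $V$ repeated $r$ times.
\end{enumerate}

The deepest input is the description of the vanishing cycles due to Portilla Cuadrado and Salter. It holds for all plane curve singularities of genus at least $5$ other than those of types $A$ and $D$, and hence for $h$.

\begin{thm}[{\cite[Theorem B]{pcs}}] \label{thm:pcs}
Frame $S_h$ by the Hamiltonian vector field of $h$. A non-separating simple closed curve $C \subset S_h$ is a vanishing cycle if and only if $w(C)=0$.
\end{thm}

Finally, we need to recognize this framing. On a framed surface with connected boundary, the \dfn{Arf invariant} is $\sum_i (w(a_i)+1)(w(b_i)+1)$ modulo $2$, where the curves $a_i,b_i$ form a geometric symplectic basis.

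\begin{thm}[\cite{kawazumi, rw}] \label{thm:arf}
On a compact oriented surface of genus at least $2$ with one boundary component, two framings with the same Arf invariant are related by an orientation-preserving diffeomorphism and a homotopy.
\end{thm}

\subsection{Embeddings into Milnor Fibers}

\begin{prop} \label{prop:embed}
Let $W$ be a connected $4$-dimensional Weinstein domain with a volume form $\Omega$. There is an integer $m$ such that, for every isolated singularity $f: (\cc^3,0) \to (\cc,0)$ of multiplicity at least $m$, there is a Liouville embedding $j: W \to M_f$ with the following properties:
\begin{enumerate}
\item $j^*\Omega_f$ is homotopic to $\Omega$, and
\item $j_*$ identifies $H_2(W)$ with a direct summand of $H_2(M_f)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem~\ref{thm:gp}, we may assume that $W = |S; C_1, \ldots, C_n|$, and after a stabilization, that $n \geq 1$. The form $\Omega$ gives a framing of $S$ with $w(C_i)=0$. Attach $1$-handles to $S$ to make its boundary connected, and extend the framing. Then take boundary connected sums with at least one framed one-holed torus until the genus is $\nu(\nu-1)/2$ for some $\nu \geq 5$. The winding numbers on the last summand are arbitrary, so we may realize either Arf invariant. By Theorem~\ref{thm:arf}, we may identify the resulting framed surface with $S_h$.

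Attaching $1$-handles is injective on $H_1$, so each $C_i$ is homologically non-trivial in $S_h$. As $\partial S_h$ is connected, $C_i$ is non-separating. By Theorem~\ref{thm:pcs} and fact (1), we have $C_i = \psi_i(V_1)$ for some $\psi_i \in \Gamma_h$.

Let $B = V^{\nu(\nu+1)}$ and $g = h + z^{n\nu(\nu+1)}$. By fact (2), Lemma~\ref{lem:auroux} applies to $B$. Together with fact (3), this shows that $M_g$ is deformation equivalent to
\[ X = |S_h; \psi_1(B), \ldots, \psi_n(B)|. \]
This sequence of curves contains $C_1, \ldots, C_n$ as a subsequence, so $X$ is obtained from $W$ by attaching Weinstein handles of index $1$ and $2$. It follows that $H_3(X,W)=0$ and that $H_2(X,W)$ is free, so $H_2(W)$ is a direct summand of $H_2(X)$. Every curve in the sequence has winding number zero, so the framing of $S_h$ defines a volume form on $X$. This form restricts to $\Omega$ because the framing restricts to the given one on $S$. It is the only volume form on $X$ up to homotopy, since $X$ is simply connected.

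Now let $m = \mu(g)+2$, where $\mu(g)$ is the Milnor number. If $f$ has multiplicity at least $m$ and $t \neq 0$, then $f+tg$ and $tg$ have the same $(\mu(g)+1)$-jet. By Tougeron's finite determinacy theorem (see \cite[\S 2]{keating:tori}), the germ $f+tg$ is equivalent to $tg$, and hence to $g$. Thus $f$ is adjacent to $g$, and we compose with the embedding of Theorem~\ref{thm:adjacent}. That embedding pulls $\Omega_f$ back to $\Omega_g$, again by uniqueness.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}

In light of Proposition~\ref{prop:embed}, it suffices to find the tori in one Weinstein domain.

\begin{prop} \label{prop:model}
There are a connected $4$-dimensional Weinstein domain $W$, a volume form $\Omega$ on $W$, and a primitive class $v \in H_2(W)$ such that, for every $k \geq 0$, the class $kv$ is represented by an embedded exact Lagrangian torus $T_k$ of Maslov class zero.
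\end{prop}

In Section~\ref{ssec:build}, we build $W$ together with a fibered hypersurface, and in Section~\ref{ssec:volume}, we define $\Omega$. The tori are constructed in Section~\ref{ssec:tori}.

\subsection{Building the Domain}
\label{ssec:build}

Start with the unit disk and its radial Liouville form. Attach one Weinstein $1$-handle at the ends of the horizontal diameter and another at the ends of the vertical diameter. The result is a one-holed torus $(F,\lambda_F)$. The diameters and the cores of the handles form simple closed curves $a$ and $b$, which we orient arbitrarily. They meet once, they are tangent to the Liouville field, and $\lambda_F$ restricts to zero on each of them.

Let $(q,p)$ be coordinates on $T^*S^1$, and let $\delta$ be the zero section, oriented by $\partial_q$. The manifold
\[ X_0 = \widehat{F} \times T^*S^1, \qquad \lambda = \lambda_F + p\,dq, \]
is the completion of a Weinstein domain $W_0$. It contains three fibered hypersurfaces:
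\[
\begin{array}{lll}
N_0 = \widehat{F} \times \delta, & \text{with base } (\widehat{F},\lambda_F) & \text{and fiber } \delta;\\[2pt]
N_+ = a \times \{p>0\}, & \text{with base } (\{p>0\}, p\,dq) & \text{and fiber } a;\\[2pt]
N_- = b \times \{p<0\}, & \text{with base } (\{p<0\}, p\,dq) & \text{and fiber } b.
\end{array}
\]
They are pairwise disjoint, as they are distinguished by the sign of $p$, and each is invariant under the flow of $Z$.

It follows that they meet $\partial W_0$ transversely in three disjoint tori $K_0$, $K_+$, and $K_-$. The flow of $Z$ identifies these tori with $\partial F \times \delta$, $a \times \{p=1\}$, and $b \times \{p=-1\}$, and it preserves $\ker \lambda$. Their characteristic foliations are therefore the product foliations by copies of $\delta$, $a$, and $b$. The characteristic foliation of a closed surface determines the nearby contact structure \cite[Theorem 2.5.22]{geiges}, so each torus has a neighborhood in $\partial W_0$ with coordinates
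\[ (\theta,y,z) \in S^1 \times (-\epsilon,\epsilon) \times S^1 \]
in which the torus is $\{y=0\}$ and the contact structure is $\ker(dz+y\,d\theta)$. Changing the signs of $(y,z)$ if necessary, we may assume that $dz+y\,d\theta$ is a positive multiple of $\lambda$. Changing the signs of $(\theta,y)$, we may assume that $\partial_\theta$ induces the chosen orientations of $\delta$, $a$, and $b$.

Now move $\partial W_0$ along the flow of $Z$ so that $\lambda|_{\partial W_0} = dz+y\,d\theta$ near the three tori. Let $t$ be the flow coordinate, with $\partial W_0 = \{t=0\}$. Near $\partial W_0$, each of our hypersurfaces is $\{y=0\}$, and $\lambda$ restricts to $e^t dz$ on it. Its fibers are thus the $\theta$-circles. In particular, its intersection with $W_0$ is a union of fibers. Denote the bases of these intersections by $\Sigma_0$, $\Sigma_+$, and $\Sigma_-$. The surface $\Sigma_0 \subset \widehat{F}$ is a compact one-holed torus containing $a$ and $b$. Each $\Sigma_\pm$ is a half-open annulus, whose open end is at $p=0$.

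Choose two distinct fibers in $K_0$ and one fiber in each of $K_+$ and $K_-$. Define $W$ by attaching two round handles to $W_0$, using the coordinates above. The first handle joins one of the fibers in $K_0$ to the fiber in $K_+$, and the second joins the other to the fiber in $K_-$. By Section~\ref{ssec:round}, the domain $W$ is Weinstein and is obtained from $W_0$ by attaching handles of index $1$ and $2$. Hence $H_2(W_0) = H_1(F) \otimes H_1(\delta)$ is a direct summand of $H_2(W)$, and
\[ v = [a \times \delta] \in H_2(W) \]
is primitive.

Let $N \subset W$ be the union of $(N_0 \cup N_+ \cup N_-) \cap W_0$ with the hypersurfaces $\{y=0\}$ in the two handles. The pieces agree along the attaching regions and are tangent to $Z$, so they fit together smoothly. Their fibers agree as well, with orientations. An oriented circle bundle over a connected surface with boundary is trivial, so $N$ is a fibered hypersurface. Its base $\Sigma$ consists of $\Sigma_0$, $\Sigma_+$, and $\Sigma_-$, together with one band from $\partial\Sigma_0$ to $\partial\Sigma_+$ and another from $\partial\Sigma_0$ to $\partial\Sigma_-$.

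Since $N \cap \partial W$ is the union of the fibers over $\partial \Sigma$, the flow of $Z$ extends $N$ to a fibered hypersurface in $\widehat{W}$. Its base $\widehat{\Sigma}$ is obtained by attaching a cylindrical end of infinite area to $\partial\Sigma$.

\subsection{Extending the Volume Form}
\label{ssec:volume}

Identify $F$ smoothly with the complement of a disk in $\rr^2/\zz^2$, and frame it by a constant vector field. A non-separating simple closed curve in $F$ is isotopic in $\rr^2/\zz^2$ to a straight line, so it has winding number zero. Frame $T^*S^1$ by $\partial_q$. The two framings define a volume form $\Omega_0$ on $X_0$, for which the phase of a product of two curves is the sum of their tangent angles.

\begin{lem} \label{lem:volume}
There is a volume form $\Omega$ on $W$ whose restriction to $W_0$ is homotopic to $\Omega_0$.
\end{lem}

\begin{proof}
Give each round handle a volume form that is constant in the coordinates $(\theta,y,u,s)$. Each attaching region retracts onto its attaching circle $\Lambda$. To compare the two volume forms there, it is enough to compare the degrees along $\Lambda$ of the phases that they assign to the Lagrangian planes spanned by $Z$ and $T\Lambda$.

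In the handle, these planes are tangent to the annulus $\{y=s=0\}$, whose phase is constant. In $X_0$, they are tangent to the cylinder swept out by $\Lambda$ under the flow of $Z$. This cylinder is the product of a trajectory in $\widehat{F}$ with $\delta$, or the product of $a$ or $b$ with half of a cotangent fiber. Since $\delta$, $a$, and $b$ have winding number zero, both degrees vanish. The volume forms are therefore homotopic on the attaching regions, and they may be glued.
\end{proof}

\subsection{Constructing the Tori}
\label{ssec:tori}

We now apply the lemmas of Section~\ref{sec:liouville} to three curves in $\Sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Fix $k \geq 0$. The class $(k-1)[a]-[b]$ is primitive in $H_1(\Sigma_0)$, so it is represented by an oriented non-separating simple closed curve $e$. Choose $p_0>0$ so small that $(a \cup b) \times \{|p| \leq p_0\}$ lies in the interior of $W_0$, and let
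\[ c_\pm = \{p = \pm p_0\} \subset \Sigma_\pm, \]
both oriented by $-\partial_q$.

The torus $T(e)$ is $e \times \delta$. The torus $T(c_+)$ is $a \times \{p=p_0\}$, and its orientation $(-\partial_q, \dot{a})$ is equivalent to $(\dot{a}, \partial_q)$. The same reasoning applies to $T(c_-)$, and so
\begin{equation} \label{eq:classes}
[T(e)] = [e \times \delta], \qquad [T(c_+)] = [a \times \delta], \qquad [T(c_-)] = [b \times \delta].
\end{equation}
All three tori lie in $W_0$ and are products of curves of winding number zero, so they have Maslov class zero. In the notation of Lemma~\ref{lem:maslov}, applied to $\widehat{\Sigma}$ and $\Omega$, this means that
\begin{equation} \label{eq:windings}
d = 0 \quad \text{and} \quad w(e) = w(c_+) = w(c_-) = 0.
\end{equation}

Next we choose the arcs for the band sum. The annuli $\Sigma_\pm$ are oriented by $dp \wedge dq$, so the left side of $c_\pm$ is the side on which $p$ is larger. Thus $\partial\Sigma_+$ lies to the left of $c_+$, while $\partial\Sigma_-$ lies to the right of $c_-$. Cutting $\Sigma_0$ along $e$ yields a pair of pants. In it, there are disjoint arcs from the left side of $e$ to the foot of the first band and from the right side of $e$ to the foot of the second. Continue these arcs through the bands to $c_+$ and $c_-$. The resulting arcs $\eta_\pm$ satisfy the hypotheses of Lemma~\ref{lem:band}. Let $\gamma \subset \Sigma$ be the band sum.

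By Lemma~\ref{lem:band} and Equation~\eqref{eq:windings}, we have $w(\gamma)=0$, so $T(\gamma)$ has Maslov class zero. By Lemma~\ref{lem:band} and Equation~\eqref{eq:classes},
\[ [T(\gamma)] = ([e]+[a]+[b]) \times [\delta] = kv. \]

It remains to make the torus exact. Regard $a$ as a curve in $\Sigma_0$. It is disjoint from $c_\pm$, so
\begin{equation} \label{eq:meets-a}
\gamma \cdot a = e \cdot a = \pm 1.
\end{equation}
In particular, $\gamma$ is non-separating. By Lemma~\ref{lem:exact}, it is isotopic in $\widehat{\Sigma}$ to a curve $\gamma'$ with $\int_{\gamma'} \beta = 0$. The torus $T(\gamma') \subset \widehat{W}$ is embedded and exact, and it is isotopic to $T(\gamma)$ through embedded Lagrangian tori. It therefore has the same homology class and Maslov class. Let $T_k$ be its image in the interior of $W$ under the flow of $-Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
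Apply Proposition~\ref{prop:embed} to the pair $(W,\Omega)$ of Proposition~\ref{prop:model}, which does not depend on $k$. The tori $j(T_k)$ are embedded and exact. They have Maslov class zero by property (1), and they represent the multiples of the class $j_*v$, which is primitive by property (2).
\end{proof}

\section{Proof of Corollary~\ref{cor:fillings}}
\label{sec:cor}

The fillings are obtained from $M_f$ by Luttinger surgery on $T_0$. We first compute the framing of $T_0$ and then check that the surgery preserves exactness.

For a loop $\ell$ in the complement of $T_0$, let $\lk(\ell,T_0)$ be the intersection number of $\ell$ with a $3$-chain bounded by $T_0$. This number does not depend on the chain, since $H_3(W) = H_3(M_f) = 0$. Angular coordinates $(x_1,x_2)$ on $T_0$ trivialize $T^*T_0$, and hence the normal bundle of $T_0$. The push-off of a loop on $T_0$ along a constant section is its \dfn{Lagrangian push-off}.

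\begin{lem} \label{lem:linking}
There are angular coordinates on $T_0$ such that the Lagrangian push-off $\ell$ of an $x_1$-circle satisfies $\lk(\ell,T_0) = \pm 1$.
\end{lem}

\begin{proof}
The statement is invariant under Lagrangian isotopies and Liouville embeddings, so we may prove it for the torus $T(\gamma) \subset W$ of Section~\ref{ssec:tori} with $k=0$. We may assume that $\gamma$ is transverse to $a$ in $\Sigma_0$. Let $x_1$ parametrize $\gamma$ and let $x_2$ parametrize the fiber.

Under the identification of the normal bundle with the cotangent bundle, a vector field that is tangent to $N$ and normal to $T(\gamma)$ corresponds to a nowhere zero multiple of $dx_1$. In the normal bundle of the torus, this field is homotopic to a field normal to $N$. We may therefore obtain $\ell$ by pushing $\iota(\gamma \times \{0\})$ slightly off of $N$, in the direction that increases $p$ along $N_0$.

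Let $D$ be a $2$-chain in $\Sigma$ with $\partial D = \gamma - e - c_+ - c_-$. Since $k=0$, there is also a $2$-chain $E$ in the interior of $\Sigma_0$ with $\partial E = e+a+b$. With suitable orientations, $T(\gamma)$ bounds the sum of the four chains
\[ \iota(D \times S^1), \quad E \times \delta, \quad a \times \{0 \leq p \leq p_0\}, \quad b \times \{-p_0 \leq p \leq 0\}. \]
The first lies in a compact part of $N$, which is embedded, so it misses $\ell$ when the push is small. The other three lie in the interior of $W_0$, so they miss the parts of $\ell$ in the round handles. The part of $\ell$ near $N_+$ has $p>0$ and has been pushed off of $a \times T^*S^1$, so it misses all three as well. The same holds for the part near $N_-$.

What remains is the part of $\ell$ that lies over $\gamma \cap \Sigma_0$ at a small positive value of $p$. It meets only the third chain, and it does so once for each point of $\gamma \cap a$. The sign of each intersection is a fixed multiple of the corresponding sign in $\Sigma_0$. By Equation~\eqref{eq:meets-a}, the total is $\pm 1$.
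\end{proof}

We use the description of Luttinger surgery \cite{luttinger} given in \cite{adk}. Identify a neighborhood of $T_0$ in the interior of $M_f$ with
\[ U_r = T^2 \times [-r,r]^2 \subset T^*T^2, \]
using the coordinates $(x_1,x_2)$ of Lemma~\ref{lem:linking} and dual coordinates $(y_1,y_2)$. Since $T_0$ is exact, we may add to $\lambda$ the differential of a function supported near $U_r$ so that $\lambda = y_1\,dx_1 + y_2\,dx_2$ on $U_r$.

Choose a smooth function $\rho$ with $\rho(t)=0$ for $t \leq -r/3$, with $\rho(t)=1$ for $t \geq r/3$, and with $\int t\rho'(t)\,dt = 0$. For $n \in \zz$, define a symplectomorphism $\phi$ of $U_r \setminus U_{r/2}$ by
\[ \phi(x_1,x_2,y_1,y_2) = (x_1 + n\rho(y_1), x_2, y_1, y_2) \quad \text{if } y_2 \geq r/2, \]
and by the identity elsewhere. Let $M(n)$ be the result of gluing $U_r$ to $M_f \setminus U_{r/2}$ by $\phi$. We verify the three required properties in turn.

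\begin{description}
\item[Exactness] We have $\phi^*\lambda = \lambda + dG$, where $G = n\int_{-r}^{y_1} t\rho'(t)\,dt$ if $y_2 \geq r/2$ and $G=0$ elsewhere. The function $G$ is smooth because the integral vanishes for $|y_1| \geq r/3$. Cutting off $G$, we obtain a primitive for the symplectic form on $M(n)$ that equals $\lambda$ near the boundary. Thus $M(n)$ is a Liouville filling of $\partial M_f$.

\item[Chern class] Since $T_0$ has Maslov class zero, the restriction of $\Omega_f$ to $U_r$ is homotopic to a constant volume form. In the constant frame, the derivative of $\phi$ is a shear, and scaling the shear deforms it to the identity through symplectic matrices. The volume forms on the two pieces are therefore homotopic on the overlap, and $c_1(M(n))=0$.

\item[Homology] We have $H_1(M_f)=0$ and $[T_0]=0$. The exact sequence of the pair $(M_f, M_f \setminus T_0)$ then shows that $H_1(M_f \setminus T_0)$ is freely generated by the meridian $\sigma$ of $T_0$, and that the coefficient of $\sigma$ is the linking number. The effect of the gluing on $H_1$ is to kill the class $\sigma \pm n\ell$. By Lemma~\ref{lem:linking},
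\[ H_1(M(n)) \cong \zz/(1 \pm n)\zz, \]
with a sign that does not depend on $n$.
\end{description}

For $j \geq 0$, let $M_j$ be the manifold $M(n)$ with $1 \pm n = j$. A loop in $\partial M_f$ has linking number zero with $T_0$, as $T_0$ bounds a chain in the interior of $M_f$. Hence the map $H_1(\partial M_j) \to H_1(M_j)$ is zero, and it is not surjective when $j \neq 1$. On the other hand, a $4$-dimensional Stein domain is built from a collar of its boundary by attaching handles of index at least $2$, so the corresponding map is always surjective. Thus $M_j$ is not homeomorphic to a Stein domain for $j \neq 1$, which proves the corollary. \qed

\end{document}
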